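\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Hk}{\mathcal{H}}
\newcommand{\Aut}{\operatorname{Aut}}

\title{Boundary-transitive hyperbolic groups are of type I}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A totally disconnected, locally compact group is uniformly admissible if each
compact open subgroup has fixed spaces of bounded dimension in the irreducible
unitary representations of the group. We show that a totally disconnected,
locally compact, hyperbolic group which is transitive on its boundary has this
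property, and that its Hecke algebras are finite modules over their centres.
In particular, closed boundary-transitive groups of automorphisms of locally
finite trees are CCR, and hence of type~I. This proves the conjectures of
Nebbia and of Houdayer and Raum.
\end{abstract}

\section{Introduction}\label{sec:intro}

Hyperbolic groups that are totally disconnected and locally compact behave in
several respects like algebraic groups of rank one over a local field.
Baumgartner, M\"oller and Willis \cite{BMW} made one such resemblance precise
by proving that these groups have flat-rank at most~$1$. Their argument sets
the theory of the scale against a geometric fact: in a locally finite
hyperbolic graph, rays with a common end point stay within a bounded distance
of each other.

We establish another such resemblance for unitary representations. Bernstein
\cite{Ber} proved that a reductive group over a non-archimedean local field is
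uniformly admissible, and therefore CCR and of type~I (see
Definition~\ref{def:adm}). He later showed that its Hecke algebras are finite
modules over finitely generated centres \cite{BD}; we call such algebras
\emph{centrally finite}. Our main result is that neither statement needs any
algebraic structure in the hyperbolic case.

\begin{theorem}\label{thm:main}
Let $G$ be a totally disconnected, locally compact, hyperbolic group that is
transitive on its boundary. Then the Hecke algebra of $G$ with respect to each
compact open subgroup is centrally finite. Consequently $G$ is uniformly
admissible, CCR and of type~I.
\end{theorem}

The question behind this theorem was first asked for trees. Nebbia \cite{Neb}
showed that a closed, unimodular, vertex-transitive group of automorphisms of
a regular tree can be CCR only if it is transitive on the boundary, and
conjectured the converse. Houdayer and Raum \cite{HR} stated the corresponding
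conjecture for the type~I property. The conjectures were known to hold for
algebraic groups \cite{Ber}, for the full automorphism group \cite{Ols}, and
for groups with Tits' independence property \cite{Ama,Cio}. The most recent
advance known to us is that of Semal \cite{Sem}, who treated the groups
classified by Radu and thereby all trees whose valencies lie in a certain set
of density one. In the opposite direction, Caprace, Kalantar and Monod
\cite{CKM}, extending \cite{HR}, showed that type~I forces transitivity on the
boundary. The next theorem, which is proved in Section~\ref{sec:trees},
settles both conjectures.

\begin{theorem}\label{thm:trees}
Let $T$ be a locally finite tree with at least three ends and let $G$ be a
closed subgroup of $\Aut(T)$. Each of the following statements implies the
next:
\begin{enumerate}
\item[(i)] $G$ is transitive on the ends of $T$;
\item[(ii)] every Hecke algebra of $G$ is centrally finite;
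\item[(iii)] $G$ is uniformly admissible;
\item[(iv)] $G$ is CCR;
\item[(v)] $G$ is of type~I.
\end{enumerate}
If $G$ is non-amenable and acts minimally on $T$, then all five are
equivalent.
\end{theorem}

Hyperbolicity is used only to show that the whole group lies within a bounded
distance, on both sides, of one cyclic subgroup. A further aim of the paper is
to show that this condition suffices by itself. The proof uses the scale and
the space of compact open subgroups, and is given in Section~\ref{sec:cartan}.

\begin{theorem}\label{thm:cartan}
Let $G$ be a totally disconnected, locally compact group. Suppose that
$G=C\langle a\rangle C$ for some $a\in G$ and some compact set $C$. Then every
Hecke algebra of $G$ is centrally finite, and $G$ is uniformly admissible.
\end{theorem}

The bounds that we obtain on the dimensions of fixed spaces are not explicit.
We also do not know whether $\langle a\rangle$ may be replaced in
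Theorem~\ref{thm:cartan} by an abelian group of higher rank; see
Conjecture~\ref{conj:higher}.

\section{Basic concepts}\label{sec:basics}

Throughout, $G$ is a totally disconnected, locally compact group, and algebras
and representations are complex. An action of $G$ on a connected, locally
finite graph is called \emph{proper} if the vertex stabilizers are compact and
open.

\begin{definition}[hyperbolic group]
A \emph{rough Cayley graph} of $G$ is a connected, locally finite graph with a
proper, vertex-transitive action of $G$. The group is \emph{hyperbolic} if it
has a Gromov-hyperbolic rough Cayley graph $X$, and its \emph{boundary} is
then $\partial X$. It is \emph{non-elementary} if $\partial X$ has at least
three points.
\end{definition}

The boundary is a compact metrizable space on which $G$ acts continuously, and
it does not depend on the choice of $X$; see \cite{BMW}.

Let $X$ be any connected, locally finite graph with $\delta$-slim triangles,
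and let $o$ be a vertex. An automorphism $a$ of $X$ is \emph{hyperbolic} if
there is $\tau>0$ such that $d(o,a^n.o)\ge\tau|n|$ for all $n\in\mathbb{Z}$.
The map $n\mapsto a^n.o$ is then a quasi-geodesic with distinct end points
$\omega_+$ and $\omega_-$, and $a^{\pm n}.\xi\to\omega_\pm$ as $n\to\infty$
for every boundary point $\xi\ne\omega_\mp$. We need two standard facts, for
which see \cite[III.H.1 and III.H.3]{BH}.
\begin{enumerate}
\item[(H1)] A $(\lambda,c)$-quasi-geodesic segment is at Hausdorff distance at
most $R_1(\delta,\lambda,c)$ from any geodesic with the same end points.
\item[(H2)] Suppose that a $(\lambda,c)$-quasi-geodesic ray and a geodesic ray
converge to the same boundary point and start at distance at most $D$ from
each other. Then their Hausdorff distance is at most
$R_2(\delta,\lambda,c,D)$.
\end{enumerate}

Compactly supported complex measures on $G$ form a $*$-algebra under
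convolution. We write $g$ for the point mass at $g\in G$, and $e_V$ for the
normalized Haar measure of a compact open subgroup $V$. Then $g^*=g^{-1}$,
$e_V^*=e_V$, and
\begin{equation}\label{eq:idem}
g\,e_V\,g^{-1}=e_{gVg^{-1}},\qquad
e_Ve_W=e_We_V=e_V\quad\text{if } W\le V.
\end{equation}

\begin{definition}[Hecke algebra]
The \emph{Hecke algebra} $\Hk(G,V)$ is the $*$-algebra of compactly supported,
$V$-bi-invariant measures on $G$. An algebra is \emph{centrally finite} if its
centre is a finitely generated algebra over which it is a finitely generated
module.
\end{definition}

The unit of $\Hk(G,V)$ is $e_V$. The measure $e_Vge_V$ depends only on the
double coset $VgV$, and these measures, one for each double coset, form a
basis. If $W\le V$, then $\Hk(G,V)=e_V\Hk(G,W)e_V$. The regular representation
on $L^2(G)$ is a faithful $*$-representation of $\Hk(G,V)$.

\begin{definition}[admissibility]\label{def:adm}
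The group $G$ is \emph{uniformly admissible} if for each compact open subgroup
$V$ there is a number $d(V)$ such that the space of $V$-fixed vectors in every
irreducible unitary representation has dimension at most $d(V)$. It is
\emph{CCR} if $\pi(f)$ is a compact operator for every irreducible unitary
representation $\pi$ and every $f\in L^1(G)$. It is \emph{of type~I} if every
unitary representation generates a von Neumann algebra of type~I.
\end{definition}

CCR groups are of type~I \cite{Dix}. The two results that follow are the
external tools in the proof of Theorem~\ref{thm:main}. For the first, let
$a\in G$, let $W$ be a compact open subgroup, and put
\[
W_+=\bigcap_{k\ge0}a^kWa^{-k},\qquad W_-=\bigcap_{k\ge0}a^{-k}Wa^{k}.
\]
One says that $W$ is \emph{tidy above} for $a$ if $W=W_+W_-$.

\begin{theorem}[Willis {\cite[Lemma~1]{Wil}}]\label{thm:tidy}
For every $a\in G$ and every compact open subgroup $U$ there is $m\ge0$ such
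that $\bigcap_{k=0}^m a^kUa^{-k}$ is tidy above for $a$.
\end{theorem}

A finitely generated unital algebra has \emph{at most linear growth} if the
products of at most $m$ generators span a space of dimension $O(m)$. Its
Gelfand--Kirillov dimension is then $1$, or it is finite-dimensional. An
algebra is \emph{semiprime} if it has no non-zero nilpotent ideal.

\begin{theorem}[Small, Stafford and Warfield \cite{SSW}]\label{thm:SSW}
A finitely generated algebra of Gelfand--Kirillov dimension one over a field
satisfies a polynomial identity. If it is semiprime, then it is a finitely
generated module over its centre.
\end{theorem}

In the second case the centre is a finitely generated algebra, by the
Artin--Tate lemma \cite[13.9.10]{MR}. Thus a semiprime, finitely generated
algebra of at most linear growth is centrally finite.

\section{Bounding representations of topological groups}\label{sec:reps}

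The next proposition reduces our statements about representations to
statements about Hecke algebras. Its proof is standard. Recall that a
representation is \emph{smooth} if all vectors have open stabilizers, and that
an irreducible smooth representation is \emph{cuspidal} if its smooth matrix
coefficients have compact support.

\begin{proposition}\label{prop:reps}
Suppose that $\Hk(G,V)$ is centrally finite and is generated by $n$ elements
as a module over its centre. Then:
\begin{enumerate}
\item[(i)] the $V$-fixed vectors in any irreducible unitary representation,
and in any irreducible smooth representation, form a space of dimension at
most $\sqrt n$;
\item[(ii)] up to isomorphism, only finitely many cuspidal representations
have non-zero $V$-fixed vectors.
\end{enumerate}
If all Hecke algebras of $G$ are centrally finite, then $G$ is uniformly
admissible, CCR and of type~I.
\end{proposition}

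\begin{proof}
Write $\Hk=\Hk(G,V)$ and let $Z$ be its centre.

Let $\pi$ be an irreducible unitary representation and let $E$ be the range of
the projection $\pi(e_V)$, which is the space of $V$-fixed vectors. The span
of $\pi(G)$ is weakly dense in the algebra of all bounded operators.
Compressing by $\pi(e_V)$, we see that the image of $\Hk$ is weakly dense in
$B(E)$. Hence $Z$ acts on $E$ by scalars, and the image of $\Hk$ has dimension
at most $n$. Being finite-dimensional, this image is weakly closed. It
therefore equals $B(E)$, and $(\dim E)^2\le n$.

Now let $M$ be an irreducible smooth representation with $M^V\neq0$. Then
$M^V$ is a simple $\Hk$-module, and it determines $M$ \cite[2.10]{BZ}. It is
finitely generated over $Z$, so $\mathfrak{m}M^V\ne M^V$ for some maximal
ideal $\mathfrak{m}$ of $Z$. Simplicity gives $\mathfrak{m}M^V=0$, and so $Z$
acts by scalars, by the Nullstellensatz. The image of $\Hk$ again has
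dimension at most $n$, and $(\dim M^V)^2\le n$ by Burnside's theorem. This
proves~(i).

Suppose that $M$ is also cuspidal. Choose a non-zero linear form $\lambda$ on
$M^V$. For $v\in M^V$ let $\mu_v$ be the measure with density
$g\mapsto\lambda(e_Vg^{-1}v)$ with respect to left Haar measure. Then
$v\mapsto\mu_v$ is a non-zero homomorphism of left $\Hk$-modules from $M^V$ to
$\Hk$. Hence $M^V$ is isomorphic to a minimal left ideal of $\Hk$. A sum of
pairwise non-isomorphic minimal left ideals is direct. Since $\Hk$ is a finite
module over the Noetherian ring $Z$, it is Noetherian, and (ii) follows.

Finally, suppose that (i) holds for every $V$, with $n$ depending on $V$. For
$f\in L^1(G)$ we have $e_Vf\to f$ in $L^1(G)$ as $V$ decreases to the
identity. If $\pi$ is irreducible and unitary, then $\pi(f)$ is consequently a
norm limit of the finite rank operators $\pi(e_V)\pi(f)$, and is compact.
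\end{proof}

\section{Method of proof}\label{sec:method}

The proof has a geometric and an algebraic part, which communicate through the
following notion.

\begin{definition}[Cartan element]\label{def:cartan}
An element $a$ of $G$ is a \emph{Cartan element} if $G=C\langle a\rangle C$
for some compact set $C$. It is \emph{undistorted} if there are $\tau>0$ and a
function $\ell\colon G\to[0,\infty)$, bounded on compact sets, such that
\[
\ell(gh)\le\ell(g)+\ell(h)\quad\text{and}\quad \ell(a^n)\ge\tau|n|
\qquad(g,h\in G,\ n\in\mathbb{Z}).
\]
\end{definition}

The geometric part shows that each hyperbolic element of a boundary-transitive
group is an undistorted Cartan element. The argument resembles \cite{BMW} in studying
the orbit of a fixed point of a hyperbolic element under a compact open
subgroup, and in comparing quasi-geodesic rays that converge to one point. It
follows that the number of double cosets in a ball grows linearly with its
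radius.

The algebraic part begins, as in \cite{Ber}, by writing the basis elements of
a Hecke algebra in the form $p\,t^nq$ with $p$ and $q$ drawn from finite sets.
Bernstein does this inside one Hecke algebra. He is able to because a
reductive group has small compact open subgroups that are both tidy above and
normal in a fixed compact open subgroup. We have no such subgroups at our
disposal. We therefore take $p$, $t$ and $q$ from the Hecke algebra of a
smaller subgroup, and obtain $\Hk(G,V)$ as a corner of the algebra that they
generate. That algebra has at most linear growth, and
Theorem~\ref{thm:SSW} applies to it. In contrast with \cite{Ber}, no prior
knowledge of the irreducible smooth representations is required.

\section{Properties of hyperbolic elements and their powers}\label{sec:powers}

\subsection{A hyperbolic element of a boundary-transitive group is a Cartan
element}

The following proposition does not assume that the action is cocompact. For
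trees it is well known; compare \cite[Lemma~3.1.1]{BM}, where the same
category argument is used.

\begin{proposition}\label{prop:geom}
Let $G$ act properly on a connected, locally finite, hyperbolic graph $X$, and
transitively on $\partial X$. Then every hyperbolic element $a$ of $G$ is an
undistorted Cartan element.
\end{proposition}

\begin{proof}
Fix a vertex $o$ and let $K$ be its stabilizer. The function
$\ell(g)=d(o,g.o)$ shows that $a$ is undistorted. Choose $\lambda$ and $c$
such that $n\mapsto a^n.o$ is a $(\lambda,c)$-quasi-geodesic, and let
$\omega_\pm$ be its end points.

We first find a compact set $C_0$ with $C_0.\omega_+=\partial X$. The orbit
$K.\omega_+$ is compact. As $G/K$ is countable and $G$ is transitive on
$\partial X$, countably many translates of this orbit cover $\partial X$. By
Baire's theorem $K.\omega_+$ has non-empty interior. The translates of the
interior cover $\partial X$, again by transitivity, so finitely many of them
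do. Hence there are $g_1,\dots,g_m\in G$ such that
$C_0=g_1K\cup\dots\cup g_mK$ has the required property. Let $D$ be the maximum
of $\ell$ on $C_0$, and let $R_1$ and $R_2$ be the constants in (H1) and (H2).

Now let $g\in G$. The vertex $g.o$ lies on the $(\lambda,c)$-quasi-geodesic
$n\mapsto ga^n.o$. For each $N\ge1$ it is therefore within distance $R_1$ of a
geodesic from $ga^{-N}.o$ to $ga^N.o$. Since triangles are $\delta$-slim, it
is within distance $R_1+\delta$ of a geodesic from $o$ to one of the two
vertices $ga^{\pm N}.o$. One sign occurs for infinitely many $N$. Because $X$
is locally finite, a subsequence of the corresponding geodesics converges to a
geodesic ray $r$ that starts at $o$ and passes within distance $R_1+\delta$
of~$g.o$.

Write the end point of $r$ as $x.\omega_+$ with $x\in C_0$. The
$(\lambda,c)$-quasi-geodesic ray $n\mapsto xa^n.o$, $n\ge0$, has the same end
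point and starts within distance $D$ of $o$. By (H2) there is $n\ge0$ with
\[
d(g.o,\,xa^n.o)\le R:=R_1+\delta+R_2 .
\]
The constant $R$ is independent of $g$. The set
$C_1=\{y\in G:\ell(y)\le R\}$ is a finite union of cosets of $K$, hence
compact, and $g\in xa^nC_1$. Thus $G=C\langle a\rangle C$ with
$C=C_0\cup C_1$.
\end{proof}

\subsection{Powers of an element give powers in a Hecke algebra}

The identity for double cosets in the next proof is familiar from the theory
of the scale \cite{Wil,Mol}.

\begin{lemma}\label{lem:powers}
Let $W$ be tidy above for $a$ and put $t=e_Wae_W$. Then
\[
e_Wa^ne_W=t^n\quad\text{and}\quad e_Wa^{-n}e_W=(t^*)^n\qquad(n\ge0),
\]
where $t^0=(t^*)^0=e_W$.
\end{lemma}

\begin{proof}
Taking inverses in $W=W_+W_-$ gives $W=W_-W_+$. For $n\ge0$ we have
$a^nW_-a^{-n}\le W$ and $a^{-1}W_+a\le W$, by the definition of $W_\pm$. Hence
\[
a^nWa=(a^nW_-a^{-n})\,a^{n+1}\,(a^{-1}W_+a)\subseteq Wa^{n+1}W .
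\]
It follows that
\[
(e_Wa^ne_W)\,t=\int_W e_W\,a^nwa\,e_W\;de_W(w)=e_Wa^{n+1}e_W ,
\]
because the integrand is constant. The first formula follows by induction, and
the second by taking adjoints.
\end{proof}

\section{Proof of the Main Result}\label{sec:main}

Two lemmas lead up to Proposition~\ref{prop:key}, which contains the algebraic
part of the argument. The first places a Hecke algebra inside a finitely
generated algebra, and the second bounds the growth of that algebra.

\begin{lemma}\label{lem:corner}
Suppose that $G$ has a Cartan element, and let $V$ be a compact open subgroup.
Then there are a compact open subgroup $W\le V$ and a finitely generated
$*$-subalgebra $B$ of $\Hk(G,W)$, containing $e_W$ and $e_V$, such that
\[
\Hk(G,V)=e_VBe_V .
\]
\end{lemma}

\begin{proof}
Let $G=C\langle a\rangle C$ with $C$ compact. Choose finite sets
$P,Q\subseteq G$ with $C\subseteq VP$ and $C\subseteq QV$. By
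Theorem~\ref{thm:tidy}, the compact open subgroup
\[
V\cap\bigcap_{x\in P}x^{-1}Vx\cap\bigcap_{y\in Q}yVy^{-1}
\]
contains a compact open subgroup $W$ that is tidy above for $a$. For $x\in P$
and $y\in Q$, the identities \eqref{eq:idem} give
\[
e_Vx=x\,e_{x^{-1}Vx}=e_V\,x\,e_W=:p_x,\qquad
y\,e_V=e_{yVy^{-1}}\,y=e_W\,y\,e_V=:q_y .
\]
Since $W\le V$, the measures $p_x$, $q_y$ and $e_V$ belong to $\Hk(G,W)$. Let
$B$ be the subalgebra generated by these, by $e_W$ and $t=e_Wae_W$, and by all
of their adjoints.

Each $g\in G$ lies in $Vxa^nyV$ for some $x\in P$, $y\in Q$ and
$n\in\mathbb{Z}$. Then
\[
e_V\,g\,e_V=e_V\,xa^ny\,e_V=p_x\,(e_Wa^ne_W)\,q_y ,
\]
and this element belongs to $B$ by Lemma~\ref{lem:powers}. Hence
$\Hk(G,V)\subseteq e_VBe_V$. The opposite inclusion holds because
$e_V\Hk(G,W)e_V=\Hk(G,V)$.
\end{proof}

\begin{lemma}\label{lem:growth}
Suppose that $G$ has an undistorted Cartan element, and let $W$ be a compact
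open subgroup. For every compact set $S$ containing the identity, the set
$S^m$ meets $O(m)$ double cosets of $W$. Consequently, every finitely
generated unital subalgebra of $\Hk(G,W)$ has at most linear growth.
\end{lemma}

\begin{proof}
Let $a$, $C$, $\ell$ and $\tau$ be as in Definition~\ref{def:cartan}. Let
$\alpha$ and $\beta$ be upper bounds for $\ell$ on $S$ and on $C^{-1}$
respectively. Suppose that $g\in S^m$, and write $g=ca^nc'$ with $c,c'\in C$.
Then
\[
\tau|n|\le\ell(a^n)=\ell\bigl(c^{-1}g\,c'^{-1}\bigr)\le\alpha m+2\beta .
\]
Choose finite sets $P$ and $Q$ with $C\subseteq WP$ and $C\subseteq QW$. Then
$WgW=Wxa^nyW$ for some $x\in P$ and $y\in Q$. The number of double cosets that
meet $S^m$ is therefore at most
\[
|P|\,|Q|\,\Bigl(\frac{2(\alpha m+2\beta)}{\tau}+1\Bigr).
\]

Given finitely many elements of $\Hk(G,W)$, take $S$ to be the union of $W$
and their supports. A product of at most $m$ of them is a $W$-bi-invariant
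measure supported in $S^m$. Such products span a space whose dimension is at
most the number just estimated.
\end{proof}

\begin{proposition}\label{prop:key}
If $G$ has an undistorted Cartan element, then $\Hk(G,V)$ is centrally finite
for every compact open subgroup $V$.
\end{proposition}

\begin{proof}
Let $B$ be the algebra provided by Lemma~\ref{lem:corner}. It has at most
linear growth, by Lemma~\ref{lem:growth}.

We check that $B$ is semiprime. Let $f$ belong to a nilpotent ideal of $B$.
Since $f^*\in B$, the element $f^*f$ belongs to that ideal too. In the regular
representation $f^*f$ is thus a nilpotent self-adjoint operator, and so is
zero. The regular representation being faithful, it follows that $f=0$.

By Theorem~\ref{thm:SSW} and the remark after it, the centre $Z$ of $B$ is a
finitely generated algebra, and $B=Zb_1+\dots+Zb_n$ for some
$b_1,\dots,b_n\in B$. The algebra $Ze_V$ is finitely generated and central in
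$e_VBe_V=\Hk(G,V)$, and
\[
\Hk(G,V)=\sum_{i=1}^n (Ze_V)\,(e_Vb_ie_V).
\]
Hence $\Hk(G,V)$ is a finite module over $Ze_V$, and so over its centre. That
centre is a submodule of a finite module over the Noetherian ring $Ze_V$, and
is therefore a finitely generated algebra.
\end{proof}

It remains to put the two parts together.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $G$ is compact, its Hecke algebras are finite-dimensional, hence centrally
finite. Otherwise let $X$ be a rough Cayley graph of $G$. Being infinite,
locally finite and vertex-transitive, $X$ contains a geodesic line, and so
$\partial X$ has at least two points. The limit set of $G$ is the whole of
$\partial X$. A group of isometries of a hyperbolic space whose limit set has
at least two points contains a hyperbolic element, by Gromov's classification
\cite[Section~3]{CCMT}. This element is an undistorted Cartan element by
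Proposition~\ref{prop:geom}, and Proposition~\ref{prop:key} shows that all
Hecke algebras of $G$ are centrally finite. In both cases the remaining
assertions follow from Proposition~\ref{prop:reps}.
\end{proof}

\section{Trees, double cosets and hyperbolic boundary}\label{sec:trees}

This section proves Theorem~\ref{thm:trees}, and then examines how far the
hypothesis of transitivity on the boundary is needed.

\begin{proof}[Proof of Theorem~\ref{thm:trees}]
The group $G$ acts properly on $T$. Assume (i). If $G$ is compact, then (ii)
is clear. If not, $G$ stabilizes no vertex and no edge, and by (i) it fixes no
end. By \cite[Proposition~3.4]{Tit} it then contains a hyperbolic element, and
(ii) follows from Propositions~\ref{prop:geom} and~\ref{prop:key}. The
implications from (ii) to (v) are contained in Proposition~\ref{prop:reps} and
its proof.

For the last assertion we quote the following result of \cite{CKM}. A closed,
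non-amenable group of automorphisms of a locally finite tree, which acts
minimally and is of type~I, is $2$-transitive on the ends of the tree.
\end{proof}

There is a similar characterization among hyperbolic groups.

\begin{corollary}\label{cor:lattice}
Let $G$ be a non-amenable, second countable, totally disconnected, locally
compact, hyperbolic group. If $G$ has a closed, cocompact, amenable subgroup,
then $G$ is uniformly admissible. If $G$ has a cocompact lattice, then $G$ is
of type~I if and only if it has a closed, cocompact, amenable subgroup.
\end{corollary}

\begin{proof}
Suppose that $G$ has such a subgroup. By \cite[Theorem~D]{CCMT}, the quotient
of $G$ by a compact normal subgroup is either an open subgroup of the isometry
group of a rank one symmetric space, or acts properly and cocompactly on a
locally finite tree and $2$-transitively on its ends. The first possibility is
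excluded because $G$ is totally disconnected. In the second case the ends of
the tree form the boundary of $G$, and Theorem~\ref{thm:main} applies.
Conversely, it is shown in \cite{CKM} that a hyperbolic locally compact group
of type~I with a cocompact lattice has a cocompact amenable subgroup.
\end{proof}

The linear bound of Lemma~\ref{lem:growth} holds for no other non-elementary
hyperbolic group.

\begin{proposition}\label{prop:converse}
Let $G$ be a non-elementary hyperbolic group with rough Cayley graph $X$, and
let $K$ be the stabilizer of a vertex $o$. Let $N(n)$ be the number of
$K$-orbits in the ball of radius $n$ about $o$. Then $N(n)=O(n)$ if and only
if $G$ is transitive on $\partial X$.
\end{proposition}

\begin{proof}
The $K$-orbits of vertices correspond to the double cosets of $K$. The
condition is therefore sufficient, by Proposition~\ref{prop:geom} and
Lemma~\ref{lem:growth}.

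Suppose that $N(n)=O(n)$. Let $\xi_1,\dots,\xi_m$ lie in distinct $K$-orbits
in $\partial X$, and let $r_i$ be a geodesic ray from $o$ to $\xi_i$. Assume
that $i\neq j$ and that $k_n.r_i(n)=r_j(n)$, with $k_n\in K$, for infinitely
many $n$. For these $n$ the geodesic $k_n.r_i([0,n])$ lies within distance
$\delta$ of $r_j$. If $k$ is a cluster point of the $k_n$, then the whole ray
$k.r_i$ lies within distance $\delta$ of $r_j$. This gives $k.\xi_i=\xi_j$, a
contradiction. Hence every sufficiently large sphere about $o$ contains at
least $m$ orbits, and $m\le\liminf N(n)/n$.

Thus $K$ has finitely many orbits in $\partial X$. They are closed, hence
open, and so all $G$-orbits are open. Let $a$ be a hyperbolic element. Since
$a^n.\xi\to\omega_+$ for $\xi\ne\omega_-$, the orbit $G.\omega_+$ contains
every point except possibly $\omega_-$. Likewise $G.\omega_-$ contains every
point except possibly $\omega_+$. There being a third boundary point, the two
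orbits coincide and equal $\partial X$.
\end{proof}

The following example shows that it is not enough in Theorem~\ref{thm:main}
for the group to have finitely many orbits on the boundary.

\begin{example}
Let $G=\langle a\rangle\ltimes\mathbb{F}_q(\!(z)\!)$, where $a$ acts as
multiplication by $z$. This group is hyperbolic \cite{BMW}. Its boundary is
the projective line over $\mathbb{F}_q(\!(z)\!)$, on which it has two orbits.
Put $V=\mathbb{F}_q[\![z]\!]$ and $t=e_Vae_V$. Since $aVa^{-1}\le V$ we have
$t=e_Va$, and so
\[
tt^*=e_V,\qquad t^*t=e_{a^{-1}Va}\ne e_V .
\]
The irreducible unitary representations separate the elements of $\Hk(G,V)$,
so one of them satisfies $\pi(t^*t)\neq\pi(e_V)$. On its $V$-fixed vectors
$\pi(t^*)$ is an isometry that is not surjective. These vectors therefore form
an infinite-dimensional space, and $G$ is not CCR.
\end{example}

Linear growth reflects the bound on the flat-rank in \cite{BMW}. In higher
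rank Theorem~\ref{thm:SSW} is no longer available, but Bernstein's results
suggest the following.

\begin{conjecture}\label{conj:higher}
Suppose that $G=CAC$, where $C$ is compact and $A$ is a finitely generated
abelian subgroup. Then $G$ is uniformly admissible.
\end{conjecture}

\section{Examples of groups of type I}\label{sec:examples}

We list some classes of groups to which the results apply. Each group listed
is uniformly admissible and, by Proposition~\ref{prop:reps}, has only finitely
many cuspidal representations with vectors fixed by a given compact open
subgroup.
\begin{enumerate}
\item Complete Kac--Moody groups of rank two over finite fields. These act
$2$-transitively on the ends of their trees; see the introduction to
\cite{CCMT}.
\item All closed subgroups of $\Aut(T)$ that contain a simple algebraic group
of rank one over a local field, where $T$ is the Bruhat--Tits tree of that
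group.
\item The closure of the projection of a lattice in a product of trees to one
of the factors, whenever this closure is transitive on the ends of the factor.
\item Extensions of any of these groups by an arbitrary profinite normal
subgroup. Such an extension has the same rough Cayley graphs as its quotient,
with the same action on the boundary.
\end{enumerate}
No assumption is made about the valencies, the local actions, or the existence
of automorphisms fixing a half-tree. The theorems of \cite{Ols,Ama,Cio,Sem}
use information of this kind, and in return they describe the irreducible
representations, which our method does not.

\section{Cartan elements in arbitrary groups}\label{sec:cartan}

In view of Propositions~\ref{prop:key} and~\ref{prop:reps},
Theorem~\ref{thm:cartan} will follow once we know that a Cartan element of a
non-compact group is undistorted. With no hyperbolic graph to hand, we measure
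length in the space of compact open subgroups, which is also used in
\cite{BMW}. This space carries the conjugation-invariant metric
\[
d(U,U')=\log\bigl(|U:U\cap U'|\cdot|U':U\cap U'|\bigr).
\]
The \emph{scale} $s(g)$ is the minimum of $|gUg^{-1}:gUg^{-1}\cap U|$ over all
compact open subgroups $U$. It satisfies $s(g^n)=s(g)^n$ for $n\ge0$, and
$s(g)=s(g^{-1})=1$ if and only if $g$ normalizes a compact open subgroup
\cite{Wil,Wil2}.

\begin{lemma}\label{lem:undistorted}
Every Cartan element of a non-compact group $G$ is undistorted.
\end{lemma}

\begin{proof}
Let $G=C\langle a\rangle C$. For a compact open subgroup $U$ put
$\ell_U(g)=d(U,gUg^{-1})$. This function is subadditive. It is constant on
double cosets of $U$, and hence bounded on compact sets. By the definition of
the scale,
\[
\ell_U(a^n)\ge\log\bigl(s(a^n)s(a^{-n})\bigr)
=|n|\,\log\bigl(s(a)s(a^{-1})\bigr).
\]
This proves the lemma unless $s(a)=s(a^{-1})=1$.

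In the remaining case choose $U$ to be normalized by $a$. Then $\ell_U$
vanishes on $\langle a\rangle$, and so is bounded on $G$. A subgroup whose
intersections with its conjugates have uniformly bounded index in it is
commensurable with a normal subgroup \cite{BL}. Applying this to $U$ and
passing to the closure, we obtain a compact open normal subgroup $N$ of $G$.

The infinite discrete group $G/N$ is a finite union of sets
$c\langle aN\rangle c'$, each of which is a coset of a conjugate of
$\langle aN\rangle$. If finitely many cosets cover a group, then one of the
subgroups involved has finite index \cite{Neu}. Hence $\langle aN\rangle$ is
an infinite cyclic subgroup of finite index in $G/N$. The word length on $G/N$
with respect to a finite generating set, pulled back to $G$, now has the
properties required in Definition~\ref{def:cartan}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cartan}]
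If $G$ is compact, its Hecke algebras are finite-dimensional. Otherwise they
are centrally finite by Lemma~\ref{lem:undistorted} and
Proposition~\ref{prop:key}. Uniform admissibility follows from
Proposition~\ref{prop:reps}.
\end{proof}

\end{document}
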